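\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{cor}[tw]{Corollary}
\theoremstyle{definition}
\newtheorem{deft}[tw]{Definition}
\newtheorem{rem}[tw]{Remark}

\newcommand{\qg}{\mathsf{S}}
\newcommand{\alg}{\mathsf{A}}
\newcommand{\blg}{\mathsf{B}}
\newcommand{\Hil}{\mathsf{H}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum rigidity of $0$-dimensional flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact quantum group which acts faithfully on the flag manifold of a simple
$p$-adic group of rank at least two, and respects its natural fibrations, is shown
to be a classical group. More generally, a thick spherical building which is finite,
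or compact and totally disconnected, has genuine quantum symmetries if and only if
it has a factor of rank one with at least four points. It follows that the Cantor
set carries homogeneous metrics all of whose quantum isometries are classical. It
also follows that no finite projective plane or thick generalized polygon has
quantum symmetry, and that the incidence graph of each is determined by the numbers
of homomorphisms it receives from planar graphs.
\end{abstract}

\maketitle

\section*{Introduction}

Wang discovered in \cite{Wang} that a set with at least four points has quantum
symmetries which do not come from permutations. Bichon and Banica
(\cite{Bichon}, \cite{Banica}) extended his construction to finite graphs and
finite metric spaces. For infinite spaces later work has produced two opposite
pictures. Closed connected smooth manifolds are rigid: a compact quantum group
acting on one of them faithfully and isometrically (\cite{GJ}, \cite{CG}), or just
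faithfully and smoothly (\cite{Gos}), is an ordinary group. Spaces of dimension
zero appear to be flexible. Bhowmick, Goswami and Skalski showed in \cite{BGS} that
the quantum isometry group of a natural spectral triple on the Cantor set is an
inductive limit of quantum symmetry groups of finite rooted trees, and that it is
far from commutative.

We show here that there is a rigidity theorem in dimension zero as well, and that
it is governed by the rank. The Cantor sets of \cite{BGS} are boundaries of trees,
and the $p$-adic manifold which they model is the projective line. The first example
of rank two is the manifold of incident pairs (point, line) in the $p$-adic
projective plane. It is again a Cantor set, now fibred over the space of points and
over the space of lines. We prove that a compact quantum group acting on it
faithfully and respecting both fibrations is classical. No invariant metric, no
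invariant measure and no regularity beyond continuity is assumed. The same holds for
the flag manifold of any simple group of rank at least two over a non-archimedean
local field. In fact the proof does not use the group. It applies to all thick
spherical buildings which are finite or compact and totally disconnected, including
the exotic ones, and for this class the answer is complete: genuine quantum
symmetries exist exactly when the building has a factor of rank one with at least
four points (Theorems \ref{main} and \ref{class}).

The theorem has consequences for both of the other kinds of structure considered in
\cite{BGS}, metric spaces and finite graphs. It yields homogeneous metrics on the
Cantor set whose quantum isometry group is classical (Corollary \ref{metric}). It
also shows that the incidence graph of a finite projective plane, Desarguesian or
not, has no quantum symmetry and is not quantum isomorphic to any other graph, and
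likewise for all finite thick generalized polygons (Theorem \ref{graph}). By a
theorem of Man\v{c}inska and Roberson \cite{MR}, such a graph is therefore determined
by counting homomorphisms into it from planar graphs. Hadamard matrices behave in
the opposite way, since any two Hadamard graphs of the same order are quantum
isomorphic (\cite{CM}, \cite{Gro}).

The closest earlier results known to us concern special cases. Schmidt \cite{Sch}
proved the absence of quantum symmetry for many distance-transitive graphs, among
them the incidence graphs of the smallest projective plane and of the smallest thick
generalized quadrangle. Vaes and Valvekens \cite{VV} and Rollier and Vaes \cite{RV}
studied quantum groups and tensor categories attached to Euclidean buildings of type
$\widetilde{A}_2$, and related them to the classical automorphism groups. Our
Corollary \ref{affine} should be compared with their work in that type.

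The proof uses the projections between parallel panels of a building as a substitute
for parallel transport. We show that a quantum isomorphism is compatible with this
transport, and deduce that it is classical as soon as it is classical on each panel.
On an infinite panel we find one probability measure whose `quantum image' is
central, and then contract it to a point mass, in the manner familiar from
Furstenberg's boundary theory. On a finite panel no contraction is possible. There
the transport produces two commuting groups of inner symmetries, and a dimension
count shows that they are trivial.

The article is organized as follows. After fixing notation, we show in Section 1
that every action on a $0$-dimensional compact space is a limit of actions on finite
sets. Section 2 contains two facts about classical projectivities. Quantum
isomorphisms of buildings and their transport are treated in Section 3, and the
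commutativity on panels is proved in Section 4. Section 5 contains the main theorems
and the $p$-adic examples, Section 6 the application to finite graphs, and Section 7
some remarks on Euclidean buildings.

\section*{Notations and preliminaries}

The symbol $\ot$ denotes the minimal tensor product of $C^*$-algebras. A compact
quantum group (c.q.g.) $(\qg,\Delta)$ has a canonical dense Hopf $^*$-algebra, whose
antipode is denoted by $\kappa$. We call $\qg$ \emph{classical} if it is commutative,
that is, if it is the algebra of functions on a compact group. An \emph{action} of
$\qg$ on a compact space $X$ is a unital $^*$-homomorphism
$\alpha:C(X)\to C(X)\ot\qg$ such that
$(\alpha\ot\id)\alpha=(\id\ot\Delta)\alpha$ and $\alpha(C(X))(1\ot\qg)$ has dense
linear span. We put
\[ \pi_x=(\mathrm{ev}_x\ot\id)\alpha:C(X)\to\qg,\qquad x\in X, \]
and call $\alpha$ \emph{faithful} if the ranges of the maps $\pi_x$ generate $\qg$.
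A \emph{magic unitary} is a finite matrix of projections in a non-zero unital
$C^*$-algebra in which every row and every column has sum $1$. Such a matrix is
square, and distinct entries of a row or of a column are orthogonal.

A \emph{profinite space} is a compact, metrizable, totally disconnected space,
possibly finite. We write $\LC(X)$ for the algebra of locally constant functions on
such a space, and identify clopen sets with their indicator functions. A locally
constant function on a closed subset of $X$ extends to an element of $\LC(X)$.

For buildings we refer to \cite{AB}. Let $(W,S)$ be a finite Coxeter system with
length function $\ell$, Bruhat order $\leq$ and longest element $w_0$. Its
\emph{rank} is $|S|$, and it is \emph{irreducible} if its diagram is connected. A
building of type $(W,S)$ is a set $X$ of \emph{chambers} with a Weyl distance
$\delta:X\times X\to W$. Put
\[ R_w=\{(c,d)\in X\times X:\delta(c,d)\leq w\}. \]
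For $s\in S$ the set $R_s$ is an equivalence relation. Its classes are the
\emph{$s$-panels}, and $X_s$ denotes the set of $s$-panels. The building is
\emph{thick} if all panels have at least three elements. We use the following
standard facts.

\begin{itemize}
\item[(B1)] If $\ell(vw)=\ell(v)+\ell(w)$, then $\delta(c,e)=vw$ if and only if there
is $d$ with $\delta(c,d)=v$ and $\delta(d,e)=w$, and such a $d$ is unique. Moreover
$R_{vw}$ is then the composition of the relations $R_v$ and $R_w$.
\item[(B2)] Each $t$-panel contains a unique chamber $y$ nearest to a given chamber
$z$. It is characterized by $\ell(\delta(z,y)t)>\ell(\delta(z,y))$.
\item[(B3)] An $s$-panel $P$ and a $t$-panel $Q$ are \emph{parallel at distance $w$}
if $sw=wt$, $\ell(sw)>\ell(w)$, and $\delta(z,y)=w$ for some $z\in P$, $y\in Q$. The
relation $\delta(z,y)=w$ is then the graph of a bijection $[P;Q]:P\to Q$, with
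inverse $[Q;P]$.
\item[(B4)] Let $s\neq t$ and let $st$ have order $m$. The panels of a residue of type
$\{s,t\}$ are the vertices, and its chambers are the edges, of a
\emph{generalized $m$-gon}, that is, of a bipartite graph of diameter $m$ and girth
$2m$. Vertices at distance $m$ are called \emph{opposite}. Opposite vertices $P,Q$
are parallel panels, and $[P;Q]$ maps the first edge of each geodesic from $P$ to $Q$
to its last edge.
\end{itemize}

If consecutive panels in a sequence $P_0,\ldots,P_k$ are parallel, the composed
bijection $[P_0;\ldots;P_k]:P_0\to P_k$ is called a \emph{projectivity}. The
projectivities from $P$ to itself form a group $\Pi(P)$.

By a \emph{profinite building} we mean a thick building of finite type $(W,S)$ in
which $X$ and all the sets $X_s$ are profinite spaces and the maps $X\to X_s$ are
continuous (compare \cite{BS}, \cite{GKVW}). Functions on $X_s$ will be viewed as
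functions on $X$. The relations $R_s$ are closed, so by (B1) all $R_w$ are closed.
The graph of $[P;Q]$ is $R_w\cap(P\times Q)$, so projectivities are homeomorphisms.
The basic example is the space of complete flags in $K^n$, where $K$ is a finite
field or a non-archimedean local field. Here $W$ is the symmetric group, and a panel
is obtained by varying one subspace of a flag.

\section{Actions on $0$-dimensional spaces as limits of finite actions}

The actions studied in \cite{BGS} preserve a sequence of finite partitions by
construction. In this section we show that every action on a profinite space
preserves such a sequence.

\begin{deft}\label{bij}
Let $X,X'$ be profinite spaces. A \emph{quantum bijection} from $X$ to $X'$ consists
of the following data:
\begin{itemize}
\item[(i)] refining sequences of clopen partitions of $X$ and of $X'$, each sequence
separating points (the members of the $n$-th partitions are the \emph{cells of level
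$n$});
\item[(ii)] for each $n$ a magic unitary $(u_{UU'})$ over a fixed $C^*$-algebra
$\blg$, indexed by the cells of level $n$, such that $u_{VV'}\leq u_{UU'}$ whenever
$V\subset U$ and $V'\subset U'$ are cells of level $n+1$.
\end{itemize}
\end{deft}

For fixed $V\subset U$ we have $\sum_{V'\subset U'}u_{VV'}\leq u_{UU'}$. Both sides
add up to $1$ as $U'$ varies, so equality holds, and the same is true for columns.
Hence the formulas
\[ \pi_x(U')=u_{UU'}=\pi'_{x'}(U),\qquad x\in U,\ x'\in U', \]
define unital $^*$-homomorphisms $\pi_x:\LC(X')\to\blg$ and
$\pi'_{x'}:\LC(X)\to\blg$. For fixed $f$ the function $x\mapsto\pi_x(f)$ is locally
constant.

Now let $\alpha$ be an action of a c.q.g.\ $\qg$ on a profinite space $X$. The
projective tensor product $C(X)\widehat{\ot}C(X)$ is a commutative unital Banach
algebra with spectrum $X\times X$. For $x,y\in X$ the formula
$m_{xy}(f\ot g)=\pi_x(f)\pi_y(g)$ defines a contraction from this algebra to $\qg$.
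Call an element $k$ \emph{invariant} if $m_{xy}(k)=k(x,y)1$ for all $x,y$. In the
notation of \cite{BGS} this reads $\alpha^{(2)}(k)=k\ot1$. For metrics a statement
like the next one appears in \cite{Chi}.

\begin{lem}\label{sep}
Let $k_1,\ldots,k_r$ be invariant, let $x,y\in X$ and let $U,V\subset X$ be clopen.
Suppose that the value of $(k_1,\ldots,k_r)$ at $(x,y)$ is not attained on
$U\times V$. Then $\pi_x(U)\pi_y(V)=0$.
\end{lem}

\begin{proof}
Since $m_{xy}((f\ot g)k)=\pi_x(f)m_{xy}(k)\pi_y(g)$, the kernel of $m_{xy}$ is an
ideal. It contains the elements $k_j-k_j(x,y)$. These elements and $1-U\ot V$ have no
common zero, so together they generate the unit ideal. Multiplying by $U\ot V$ we see
that $U\ot V$ lies in the kernel.
\end{proof}

\begin{tw}\label{limit}
For every action of a c.q.g.\ on a profinite space $X$, the maps $\pi_x$ restricted
to $\LC(X)$ come from a quantum bijection from $X$ to itself, and
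$\pi'_x=\kappa\circ\pi_x$.
\end{tw}

\begin{proof}
By \cite{Pod}, the ranges of the spectral projections of $\alpha$ span a dense unital
$^*$-subalgebra $\mathcal{A}\subset C(X)$, on which $\alpha$ is a counital coaction of
the Hopf $^*$-algebra of $\qg$. Each spectral projection has the form
$(\id\ot\omega)\alpha$ with $\omega\in\qg^*$.

Let $U$ be clopen. Choose $f\in\mathcal{A}$ with $\|f-U\|<1/2$, and a
finite-dimensional subcomodule of $\mathcal{A}$ containing $f$. This subcomodule has a
basis $f_1,\ldots,f_r$ such that $\alpha(f_i)=\sum_jf_j\ot v_{ji}$ with $(v_{ji})$
unitary. Unitarity shows that $k=\sum_if_i\ot\bar f_i$ is invariant, and hence so are
$\sum_i|f_i|^2\ot1$ and $1\ot\sum_i|f_i|^2$. The values of these three elements at
$(x,y)$ determine the number $\sum_i|f_i(x)-f_i(y)|^2$. This number is bounded away
from zero when $x\in U$ and $y\notin U$. Thus, if $x$ and $y$ are close enough, Lemma
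\ref{sep} gives $\pi_x(U)\pi_y(X\setminus U)=0=\pi_x(X\setminus U)\pi_y(U)$, that is,
$\pi_x(U)=\pi_y(U)$.

It follows that every map $(\id\ot\omega)\alpha$ preserves $\LC(X)$. Applying this to
the spectral projections, we find that $\mathcal{A}\cap\LC(X)$ is dense in $C(X)$. A
unital $^*$-subalgebra of $\LC(X)$ which separates points is all of $\LC(X)$, so
$\LC(X)\subset\mathcal{A}$. Hence any finite family of clopen sets lies in a
finite-dimensional subcomodule of $\LC(X)$. The unital $^*$-algebra generated by this
subcomodule is again a finite-dimensional subcomodule, and it is spanned by the cells
of a partition. On it we have $\alpha(U')=\sum_UU\ot u_{UU'}$, where $(u_{UU'})$ is a
magic unitary and $\kappa(u_{UU'})=u_{U'U}$ (\cite{Wang}). As $X$ has only countably
many clopen sets, we obtain the required sequence of partitions.
\end{proof}

\section{Projectivities in profinite buildings}

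In this section $X$ is a profinite building of irreducible type and rank at least
two. Every panel is then a vertex of a thick generalized $m$-gon with $m\geq3$, and we
argue in such a polygon. The edge joining vertices $P$ and $Y$ is written $PY$. Recall
that a path without backtracking is a geodesic if its length is at most $m$, is the
only geodesic between its ends if its length is less than $m$, and lies on a
$2m$-cycle if its length is at most $m+1$.

The following observation will be used several times. Let $P\neq V$ be neighbours of
$Y$, and let $Q$ be the end of a geodesic of length $m-1$ which leaves $Y$ through a
third neighbour. Then
\begin{equation}\label{third}
Q\text{ is opposite to }P\text{ and to }V,\qquad [P;Q;V](PY)=VY.
\end{equation}
The first lemma is due to Knarr \cite{Kn}. We include its short proof.

\begin{lem}\label{two}
For every panel $P$ the group $\Pi(P)$ is $2$-transitive on $P$.
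\end{lem}

\begin{proof}
Fix an edge $PY$ and a neighbour $V\neq P$ of $Y$. Let $z_1\neq PY$ be an edge at $P$
and let $z_2\neq VY$ be an edge at $V$. The path formed by $z_1,PY,YV,z_2$ lies on a
$2m$-cycle. Let $N$ be the vertex of this cycle opposite to $Y$. Let $Q$ be the
neighbour of $N$ on a geodesic from $Y$ to $N$ which avoids $P$ and $V$. Then
\eqref{third} holds, and $[P;Q]z_1=NQ=[V;Q]z_2$. So $[P;Q;V]$ maps $PY$ to $VY$ and
$z_1$ to $z_2$. Using two choices of $z_1$ we see that the stabilizer of any element of
$P$ is transitive on the remaining elements. Since $|P|\geq3$, the lemma follows.
\end{proof}

In particular an infinite panel has no isolated points, and so is uncountable.

\begin{lem}\label{contract}
Either $X$ is finite, or all its panels are infinite. In the second case, for every
panel $P$ and every $z^-\in P$ there are a panel $V$, a chamber $z^+\in V$ and
projectivities $\phi_j:P\to V$ such that $\phi_j(z)\to z^+$ for all $z\neq z^-$.
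\end{lem}

\begin{proof}
Consider a polygon with $m\geq3$ in which $z^-=PY$, and suppose that the panel $Y$ is
infinite. Choose a neighbour $V\neq P$ of $Y$, and neighbours $V_j\neq P,V$ of $Y$ with
$YV_j\to YV$. Fix a vertex $N$ opposite to $Y$. Let $Q_j$ and $Q$ be the neighbours of
$N$ on the geodesics from $Y$ to $N$ through $V_j$ and through $V$ respectively. As
$[Y;N]$ is continuous, $Q_j\to Q$. The vertex $Q$ is opposite to $P$ and at distance
$m-2\geq1$ from $V$. Let $z^+$ be the last edge of the geodesic from $Q$ to $V$. By
\eqref{third} we may put $\phi_j=[P;Q_j;V]$.

Let $z\in P$, $z\neq z^-$. Let $N_j$ be the vertex preceding $Q_j$ on the geodesic from
$P$ to $Q_j$ which starts with $z$. Then $\phi_j(z)$ is the last edge of a path of
length $m-1$ from $N_j$ to $V$. Walks of a given length in the polygon form a compact
space. Along any subsequence on which both paths converge, the limits are a walk of
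length $m$ from $P$ to $Q$ which starts with $z$, and a walk of length $m-1$ from its
penultimate vertex $N_\infty$ to $V$. The first walk is a geodesic.

Exactly one neighbour of $Q$ is at distance $m-3$ from $V$, and it lies on the geodesic
from $P$ to $Q$ which starts with $z^-$. As $z\neq z^-$, the vertex $N_\infty$ is a
different neighbour, so it is at distance $m-1$ from $V$. The second walk is therefore
the unique geodesic from $N_\infty$ to $V$. This geodesic passes through $Q$ and ends
with $z^+$. We conclude that $\phi_j(z)\to z^+$.

There are at least two such $z$, and the maps $\phi_j$ are injective. Thus $z^+$ is not
isolated in $V$, and so $V$ and $P$ are infinite. We have shown that if the $t$-panel
of a chamber is infinite and $st$ has order at least $3$, then its $s$-panel is
infinite. The diagram is connected and any two chambers are joined by a gallery, so if
one panel is infinite then all are. If all panels are finite then $X$ is finite,
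because $W$ is finite.
\end{proof}

\section{Quantum isomorphisms of buildings and parallel transport}

Let $X$ and $X'$ be profinite buildings of the same type $(W,S)$. Objects belonging to
$X'$ carry primes.

\begin{deft}
A \emph{quantum isomorphism} from $X$ to $X'$ is a quantum bijection with the following
property for every $s\in S$. If $f\in\LC(X'_s)$ then $c\mapsto\pi_c(f)$ is constant on
the $s$-panels of $X$, and if $g\in\LC(X_s)$ then $c'\mapsto\pi'_{c'}(g)$ is constant
on the $s$-panels of $X'$.

An \emph{action of a c.q.g.\ $\qg$ on the building} $X$ is an action $\alpha$ on the
space $X$ such that $\alpha(C(X_s))\subset C(X_s)\ot\qg$ for all $s\in S$.
\end{deft}

By Theorem \ref{limit}, an action on the building $X$ defines a quantum isomorphism
from $X$ to itself. Throughout this section and the next we fix a quantum isomorphism
from $X$ to $X'$ over a $C^*$-algebra $\blg$. For an $s$-panel $P$ let $\pi_P$ be the
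common restriction to $\LC(X_s')$ of the maps $\pi_z$, $z\in P$, and let
\[ \alg_P=C^*\big(\pi_z(f):z\in P,\ f\in\LC(X')\big)\subset\blg. \]
The range of $\pi_P$ is contained in the range of each $\pi_z$, $z\in P$, so it is
central in $\alg_P$.

We first show that the Weyl distance is preserved, uniformly on compact sets.

\begin{lem}\label{support}
Let $w\in W$ and let $E\subset\{\delta=w\}$ be compact. There is a compact set
$E'\subset\{\delta'=w\}$ such that $\pi_c(U')\pi_d(V')=0$ whenever $(c,d)\in E$ and
$U',V'$ are clopen sets with $(U'\times V')\cap E'=\emptyset$.
\end{lem}

\begin{proof}
We claim that for all $v\in W$ and all clopen $U',V'$,
\begin{equation}\label{bruhat}
(c,d)\in R_v,\quad (U'\times V')\cap R'_v=\emptyset\quad\Longrightarrow\quad
\pi_c(U')\pi_d(V')=0.
\end{equation}
This is clear for $v=1$. Otherwise write $v=v_1s$ with $\ell(v_1)<\ell(v)$, and choose
$e$ with $(c,e)\in R_{v_1}$ and $(e,d)\in R_s$. The set of all $e'$ such that
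$(c',e')\in R'_{v_1}$ for some $c'\in U'$ is compact. Its image in $X'_s$ is disjoint
from the image of $V'$. Choose a clopen set $O'\subset X_s'$ which contains the first
image and misses the second. By induction on $\ell(v)$,
\[ \pi_c(U')=\pi_c(U')\pi_e(O')=\pi_c(U')\pi_d(O'). \]
As $\pi_d(O')\pi_d(V')=0$, this proves \eqref{bruhat}. By symmetry the corresponding
statement holds for $\pi'$.

The set $E$ is disjoint from the closed set $\bigcup_{v<w}R_v$. So there is $n$ such
that no product $U\times V$ of cells of level $n$ meets both sets. Let $E'$ be obtained
from $R'_w$ by removing all products $U'\times V'$ of cells of level $n$ which meet
$\bigcup_{v<w}R'_v$. Then $E'$ is compact and contained in $\{\delta'=w\}$. If
$U\times V$ meets $E$ and $U'\times V'$ is one of the removed products, then
\eqref{bruhat} for $\pi'$ gives $u_{UU'}u_{VV'}=0$. Finally, a product of clopen sets
disjoint from $E'$ splits into finitely many such products, each of which is disjoint
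from $R'_w$ or contained in a removed product. Each of them contributes zero.
\end{proof}

\begin{lem}\label{gallery}
Let $v,w\in W$ and $t\in S$ satisfy $\ell(vwt)=\ell(v)+\ell(w)+1$. Let $E$ be a compact
set of triples $(z,d,y)$ of chambers with $\delta(z,d)=v$ and $\delta(d,y)=w$, and let
$f\in\LC(X')$. For every sufficiently fine clopen partition $\mathcal{H}$ of $X'_t$
there are functions $f^h\in\LC(X')$, real if $f$ is real, such that
\begin{equation}\label{expand}
\pi_d(f)=\sum_{h\in\mathcal{H}}\pi_z(f^h)\pi_y(h),\qquad (z,d,y)\in E.
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{support} to the pairs $(z,d)$ and to the pairs $(d,y)$ occurring in
$E$. This gives compact sets $E_1'$ and $E_2'$. Let $T$ be the compact set of all
$(z',d',y')$ with $(z',d')\in E'_1$ and $(d',y')\in E_2'$. On $T$ we have
$\delta'(z',y')=vw$. By (B2) the chamber $y'$ is determined by $z'$ and by the
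$t$-panel $[y']$ of $y'$, and by (B1) so is $d'$. Thus
$(z',d',y')\mapsto(z',[y'])$ is a homeomorphism of $T$ onto a closed subset of
$X'\times X_t'$. Consequently there is $F\in\LC(X'\times X'_t)$, real if $f$ is real,
such that $f(d')=F(z',[y'])$ on $T$. If $\mathcal{H}$ is fine enough, then
$F=\sum_hf^h\ot h$.

The locally constant function $f(d')-F(z',[y'])$ on $(X')^3$ vanishes on $T$. By
compactness it is a linear combination of indicator functions of clopen sets
$U_0\times U_1\times U_2$ such that $U_0\times U_1$ misses $E_1'$ or $U_1\times U_2$
misses $E_2'$. It is therefore annihilated by the linear map
$f_0\ot f_1\ot f_2\mapsto\pi_z(f_0)\pi_d(f_1)\pi_y(f_2)$. This is \eqref{expand}.
\end{proof}

Let $P$ be a panel parallel to a $t$-panel $Q$. Apply the lemma to the triples
$(z,y,y)$ with $z\in P$ and $y=[P;Q]z$, and multiply \eqref{expand} on the right by
$\pi_Q(h)$. We obtain the \emph{transport formula}
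\begin{equation}\label{transport}
\pi_{[P;Q]z}(f)\,\pi_Q(h)=\pi_z(f^h)\,\pi_Q(h),\qquad z\in P,\ h\in\mathcal{H}.
\end{equation}
Note that $f^h$ does not depend on $z$. The next lemma reduces our problem to a single
panel.

\begin{lem}\label{global}
If $\alg_P$ is commutative for every panel $P$, then the ranges of all the maps
$\pi_c$, $c\in X$, commute with one another.
\end{lem}

\begin{proof}
Fix a chamber $d$. It suffices to prove the following for each $s\in S$ and each
$s$-panel $P$: if the range of $\pi_d$ commutes with the range of $\pi_P$, then it
commutes with $\alg_P$. Indeed, commutation with the range of $\pi_d$ then passes from
any chamber to the adjacent chambers, and so from $d$ to all of $X$.

Let $z$ be the chamber of $P$ nearest to $d$ and put $v=\delta(z,d)$, so that
$\ell(sv)=\ell(v)+1$. Put $w=v^{-1}sw_0$ and $t=w_0sw_0$. Then $vwt=w_0$ and
$\ell(w_0)=\ell(v)+\ell(w)+1$. Choose $y$ with $\delta(d,y)=w$, and let $Q$ be the
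$t$-panel of $y$. The panels $P$ and $Q$ are parallel at distance $sw_0$.

Let $f,f_1\in\LC(X')$ with $f_1$ real, let $z_1\in P$, and put $y_1=[P;Q]z_1$. We use
\eqref{transport}, with the roles of $P$ and $Q$ exchanged, and its adjoint. For all
members $g$ of a suitable partition of $X_s'$ this gives
\[ \pi_{z_1}(f_1)\pi_P(g)=\pi_{y_1}(f_1^g)\pi_P(g),\qquad
\pi_P(g)\pi_{z_1}(f_1)=\pi_P(g)\pi_{y_1}(f_1^g). \]
The two left-hand sides are equal. For a clopen set $h\subset X_t'$ put
$T_{gh}=\pi_P(g)\pi_Q(h)\pi_P(g)$. As $\pi_{y_1}(f_1^g)$ commutes with $\pi_Q(h)$,
\[ \pi_{z_1}(f_1)T_{gh}=\pi_P(g)\pi_{y_1}(f_1^g)\pi_Q(h)\pi_P(g)
=\pi_P(g)\pi_Q(h)\pi_{y_1}(f_1^g)\pi_P(g)=T_{gh}\pi_{z_1}(f_1). \]
On the other hand, the assumption on $d$ and formula \eqref{expand} give
\[ \pi_d(f)=\sum_g\pi_P(g)\pi_d(f)\pi_P(g)=\sum_{g,h}\pi_z(f^h)T_{gh}. \]
Since $\alg_P$ is commutative, every term on the right commutes with $\pi_{z_1}(f_1)$.
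\end{proof}

\section{Commutativity on a panel}

We now assume that $(W,S)$ is irreducible of rank at least two, and prove that all the
algebras $\alg_P$ are commutative. We begin with infinite buildings.

For a probability measure $\nu$ on $X$ put $\pi_\nu(f)=\int\pi_z(f)\,d\nu(z)$. The
integrand is locally constant, so $\pi_\nu(f)$ depends continuously on $\nu$ in the
weak$^*$ topology. Call a probability measure $\nu$ on a panel $P$ \emph{central} if
$\pi_\nu(f)$ lies in the centre of $\alg_P$ for all $f\in\LC(X')$. The central measures
on $P$ form a weak$^*$-closed set.

\begin{lem}\label{central}
Every panel carries a central measure, and projectivities map central measures to
central measures.
\end{lem}

\begin{proof}
Let $P$ be an $s$-panel and fix $n$. On each of $X$ and $X'$ consider the equivalence
relation generated by lying in the same cell of level $n$ and lying in the same
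$s$-panel. Let $O$ be the class containing $P$, and let $O'$ be any class in $X'$. The
projection $p=\pi_c(O')$ does not depend on $c\in O$, and $p'=\pi'_{c'}(O)$ does not
depend on $c'\in O'$. If $O$ and $O'$ consist of $k$ and $k'$ cells of level $n$, then
\[ kp=\sum_{U\subset O}\,\sum_{U'\subset O'}u_{UU'}=k'p'. \]
Hence $p'=p=\pi_P(O')$. Choose one point in each cell contained in $O$, and let $\mu_n$
be the uniform measure on these points. For a cell $U'\subset O'$ of level $n$ we get
$\pi_{\mu_n}(U')=k^{-1}p'$. So $\pi_{\mu_n}(f)$ lies in the range of $\pi_P$ whenever
$f$ is constant on the cells of level $n$. As $X_s$ is profinite, the classes $O$
decrease to $P$ when $n\to\infty$. Any weak$^*$ limit point of the sequence $(\mu_n)$
is therefore a central measure on $P$.

Now let $\nu$ be central on $P$, let $Q$ be parallel to $P$, and let $\eta$ be the image
of $\nu$ under $[P;Q]$. Take $z\in P$, $y=[P;Q]z$ and $f_1,f_2\in\LC(X')$. Choose
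$\mathcal{H}$ so that \eqref{transport} holds for both functions. Integration of
\eqref{transport} gives $\pi_\eta(f_1)\pi_Q(h)=\pi_\nu(f_1^h)\pi_Q(h)$. Since $\pi_Q(h)$
is central in $\alg_Q$,
\begin{align*}
\pi_\eta(f_1)\pi_y(f_2)\pi_Q(h)&=\pi_\nu(f_1^h)\pi_Q(h)\pi_y(f_2)
=\pi_\nu(f_1^h)\pi_z(f_2^h)\pi_Q(h),\\
\pi_y(f_2)\pi_\eta(f_1)\pi_Q(h)&=\pi_z(f_2^h)\pi_Q(h)\pi_\eta(f_1)
=\pi_z(f_2^h)\pi_\nu(f_1^h)\pi_Q(h).
\end{align*}
The right-hand sides agree because $\nu$ is central. Summing over $h$ shows that $\eta$
is central.
\end{proof}

\begin{lem}\label{infinite}
If $X$ is infinite, then $\alg_P$ is commutative for every panel $P$.
\end{lem}

\begin{proof}
Let $\nu$ be a central measure on $P$. By Section 2 the panel $P$ is uncountable, so
some $z^-\in P$ is not an atom of $\nu$. Let $\phi_j:P\to V$ and $z^+$ be as in Lemma
\ref{contract}. The images of $\nu$ under $\phi_j$ are central measures on $V$. By
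dominated convergence they tend to the point mass at $z^+$, which is therefore central.
By Lemma \ref{two} every $z\in P$ is the image of $z^+$ under a projectivity. Thus all
point masses on $P$ are central, which means that $\alg_P$ is commutative.
\end{proof}

On a finite panel the measure constructed in Lemma \ref{central} is uniform, and a
different argument is needed. Let $a=(a_{zz'})$ be a magic unitary with entries in
$B(\Hil)$, indexed by $Z\times Z'$. For permutations $\sigma$ of $Z$ and $\sigma'$ of
$Z'$ put
\[ I(\sigma,\sigma')=\{T\in B(\Hil):a_{zz'}T=Ta_{\sigma z,\sigma'z'}\text{ for all }z,z'\}. \]
Matrix algebras spanned by a projective representation of a finite group, such as
those appearing below, are used in \cite{MRV} to construct genuine quantum
isomorphisms. The following lemma rules them out in our situation.

\begin{lem}\label{abstract}
Suppose that the entries of $a$ act irreducibly on $\Hil$ and that
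\begin{itemize}
\item[(i)] every entry of $a$ lies both in $\sum_\tau I(1,\tau)$ and in
$\sum_\rho I(\rho,1)$;
\item[(ii)] there is a $2$-transitive group $\Pi$ of permutations of $Z$ such that for
each $\sigma\in\Pi$ some space $I(\sigma,\sigma')$ is non-zero.
\end{itemize}
Then $\dim\Hil=1$.
\end{lem}

\begin{proof}
By Schur's lemma each non-zero space $I(\sigma,\sigma')$ is spanned by a unitary, and
the pairs $(\sigma,\sigma')$ for which it is non-zero form a group. Hence
$L=\{\rho:I(\rho,1)\neq0\}$ is a group, and by (ii) it is normalized by $\Pi$. Both sums
in (i) are finite-dimensional algebras containing the entries of $a$, so both are equal
to $B(\Hil)$. In particular
\begin{equation}\label{dim} (\dim\Hil)^2\leq|L|. \end{equation}

Each $\rho\in L$ gives an automorphism $\theta_\rho$ of $B(\Hil)$ with
$\theta_\rho(a_{zz'})=a_{\rho z,z'}$. The homomorphism $\rho\mapsto\theta_\rho$ is
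injective, because the rows of a magic unitary are distinct. Applying $\theta_\rho$ to
the equations which define $I(1,\tau)$ shows that it preserves this space. The spaces
$I(1,\tau)$ have dimension at most one and span $B(\Hil)$. So the maps $\theta_\rho$ are
simultaneously diagonalizable, and $L$ is abelian.

Suppose that $L$ is non-trivial. Being normalized by a $2$-transitive group, it is
transitive, and being abelian it has exactly $|Z|\geq2$ elements. By transitivity the
entries in a column of $a$ are unitarily equivalent, so they are all non-zero. They are
mutually orthogonal, whence $\dim\Hil\geq|Z|$. This contradicts \eqref{dim}. Thus $L$ is
trivial, and \eqref{dim} gives $\dim\Hil=1$.
\end{proof}

\begin{lem}\label{finite}
If $X$ is finite, then $\alg_P$ is commutative for every panel $P$.
\end{lem}

\begin{proof}
Magic unitaries are square, so $X'$ is finite too, and the quantum isomorphism is given
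by a single magic unitary $(u_{cc'})$. By Lemma \ref{support},
\begin{equation}\label{weyl}
u_{cc'}u_{dd'}=0\quad\text{unless}\quad\delta(c,d)=\delta'(c',d').
\end{equation}
For panels $P,P'$ of the same type put $u_{PP'}=\pi_P(P')$. By the first part of the
proof of Lemma \ref{central} we also have $u_{PP'}=\pi'_{P'}(P)$.

Let $P,Q$ be parallel at distance $w$. By \eqref{weyl} the product $u_{PP'}u_{QQ'}$
vanishes unless $P',Q'$ are parallel at distance $w$. If they are, then for $z\in P$,
$z'\in P'$, $y=[P;Q]z$ and $y'=[P';Q']z'$ we have
\[ u_{zz'}\,u_{PP'}u_{QQ'}=u_{zz'}u_{yy'}=u_{PP'}u_{QQ'}\,u_{yy'}. \]
The same is true with $X$ and $X'$ exchanged. Consider a non-zero product
$T=u_{P_0P_0'}\cdots u_{P_kP_k'}$ such that consecutive panels are parallel in one of the
two sequences. They are then parallel in the other sequence as well, and for
$z\in P_0$, $z'\in P_0'$,
\begin{equation}\label{chain}
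u_{zz'}T=Tu_{\sigma z,\sigma'z'},\qquad
\sigma=[P_0;\ldots;P_k],\quad\sigma'=[P_0';\ldots;P_k'].
\end{equation}

Fix an $s$-panel $P$ and an irreducible representation $\lambda$ of $\alg_P$ on $\Hil$.
The projections $u_{PP'}$ are central in $\alg_P$, so $\lambda(u_{PP'})=1$ for exactly
one $P'$, which we fix. The operators $a_{zz'}=\lambda(u_{zz'})$, $z\in P$, $z'\in P'$,
form a magic unitary and generate $\lambda(\alg_P)$. Extend $\lambda$ to a unital
completely positive map $\Lambda:\blg\to B(\Hil)$. It is automatically a bimodule map
over $\alg_P$. So if $P_0=P_k=P$ and $P_0'=P_k'=P'$ in \eqref{chain}, then
$\Lambda(T)\in I(\sigma,\sigma')$. It remains to check the two conditions of Lemma
\ref{abstract}.

Let $\sigma=[P_0;\ldots;P_k]\in\Pi(P)$. The sum of the operators $\Lambda(T)$ over all
choices of $P_1',\ldots,P'_{k-1}$ is $\Lambda(u_{PP'})=1$, so one of them is non-zero.
Together with Lemma \ref{two} this gives (ii).

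To prove (i) fix $z\in P$ and $z'\in P'$. Choose $t\in S$ such that $st$ has order at
least $3$. Choose a chamber $c$ with $\delta(z,c)=t$, and let $V$ be its $s$-panel. Let
$c'$ run over the chambers with $\delta'(z',c')=t$, and let $V'$ denote the $s$-panel of
$c'$. The polygon has no $4$-cycles, so $(z',c')$ is the only pair in $P'\times V'$ at
Weyl distance $t$. By \eqref{weyl} we get $u_{PP'}u_{VV'}=u_{zz'}u_{cc'}$, and therefore
\[ u_{zz'}=\sum_{c'}u_{PP'}u_{VV'}u_{PP'}. \]
By \eqref{third} there is a panel $Q$ parallel to both $P$ and $V$. Inserting
$1=\sum_{Q'}u_{QQ'}$ twice we obtain
\[ u_{zz'}=\sum_{c',Q',Q''}u_{PP'}u_{QQ'}u_{VV'}u_{QQ''}u_{PP'}. \]
The projectivity $[P;Q;V;Q;P]$ is the identity, so $\Lambda$ maps each term into a space
$I(1,\tau)$. Hence $a_{zz'}\in\sum_\tau I(1,\tau)$. The same expansion with $X$ and $X'$
exchanged writes $u_{zz'}$ as a sum of products to which \eqref{chain} applies with
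$\sigma'=1$. Thus also $a_{zz'}\in\sum_\rho I(\rho,1)$.

By Lemma \ref{abstract} every irreducible representation of $\alg_P$ is one-dimensional,
so $\alg_P$ is commutative.
\end{proof}

\section{The rigidity theorem and $p$-adic flag manifolds}

Lemmas \ref{infinite}, \ref{finite} and \ref{global} together prove our main result.

\begin{tw}\label{main}
Let $X$ and $X'$ be profinite buildings of the same irreducible type, of rank at least
two. Then all the entries of any quantum isomorphism from $X$ to $X'$ commute. In
particular, every c.q.g.\ acting faithfully on the building $X$ is classical.
\end{tw}

A character of the algebra generated by the entries turns the magic unitaries into
compatible permutation matrices. These define a homeomorphism $X\to X'$ which maps
$s$-panels onto $s$-panels. So two such buildings are quantum isomorphic only if they
are isomorphic. For arbitrary types we obtain the following classification.

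\begin{tw}\label{class}
A profinite building admits a faithful action of a non-classical c.q.g.\ if and only if
one of its irreducible factors has rank one and at least four chambers.
\end{tw}

\begin{proof}
The components $S_i$ of the diagram give a decomposition $X=\prod_iX^{(i)}$, where
$X^{(i)}$ may be taken to be a residue of type $S_i$. This residue is closed and is
itself a profinite building. The graph of the projection $X\to X^{(i)}$ is
$R_w\cap(X\times X^{(i)})$, with $w$ the longest element of the group generated by
$S\setminus S_i$. It is closed, so the decomposition is topological.

A profinite space with at least four points contains four disjoint, non-empty, mutually
homeomorphic clopen sets, since it has four isolated points or else contains a clopen
Cantor set. If such a space is a factor of rank one, let Wang's quantum permutation
group of four points permute these sets. Let it act trivially on the rest of this factor
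and on the other factors. This is a faithful action of a non-classical c.q.g.\ on the
building.

Suppose that there is no such factor, and consider an action on the building $X$. A
function belongs to $C(X^{(i)})$ exactly when it is constant on $s$-panels for all
$s\notin S_i$. So the action restricts to an action on the building $X^{(i)}$; the
density condition holds because $\LC(X^{(i)})$ is a counital comodule, by the proof of
Theorem \ref{limit}. For fixed $i$ the elements $\pi_c(f)$, $c\in X$,
$f\in C(X^{(i)})$, commute. This follows from Theorem \ref{main} if the rank of the
factor is at least two, and from the commutativity of $3\times3$ magic unitaries
(\cite{Wang}) otherwise. Finally let $f\in C(X^{(i)})$ and $g\in C(X^{(j)})$ with
$i\neq j$, and let $c,d\in X$. Choose a chamber $e$ whose $i$-th coordinate is that of
$c$ and whose $j$-th coordinate is that of $d$. Then $\pi_c(f)=\pi_e(f)$ commutes with
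$\pi_d(g)=\pi_e(g)$.
\end{proof}

Let $K$ be a non-archimedean local field, and let $G$ be the group of $K$-points of a
connected almost $K$-simple algebraic group of positive $K$-rank. Let $B\subset G$ be a
minimal parabolic subgroup, and let $B_s$, $s\in S$, be the parabolic subgroups which are
minimal among those properly containing $B$. The flag manifold $X=G/B$, with
$X_s=G/B_s$, is a profinite building of irreducible type whose rank is the $K$-rank of
$G$ (see \cite{GKVW}). Theorem \ref{class} therefore has the following special case.

\begin{cor}
There is a non-classical c.q.g.\ acting faithfully on $G/B$ and leaving all the
subalgebras $C(G/B_s)$ invariant if and only if the $K$-rank of $G$ is one.
\end{cor}

The fibrations can be encoded in a metric. Let $\mathcal{O}$ be the ring of integers of
$K$, let $\mathfrak{p}$ be its maximal ideal, and put $q=|\mathcal{O}/\mathfrak{p}|$. Let
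$X$ be the Cantor set of complete flags $x=(x_1\subset\cdots\subset x_{n-1})$ in $K^n$.
Put $d_i(x,y)=q^{-r}$, where $r\in\{0,1,\ldots,\infty\}$ is maximal such that
$x_i\cap\mathcal{O}^n$ and $y_i\cap\mathcal{O}^n$ agree modulo $\mathfrak{p}^r$. Choose
positive numbers $\lambda_1,\ldots,\lambda_{n-1}$ which are linearly independent over
$\mathbb{Q}$, and put
\[ d=\lambda_1d_1+\cdots+\lambda_{n-1}d_{n-1}. \]
This is a metric inducing the topology of $X$, and $GL_n(\mathcal{O})$ acts transitively
by isometries.

For any clopen partition the element $\sum_UU\ot U$ has projective norm one, as it is the
average of $f\ot f$ over the functions $f=\sum_U\pm U$. Each $1-d_i$ is a convex series of
such elements, so $d\in C(X)\widehat{\ot}C(X)$. The definition proposed in
\cite[Section 5]{BGS} thus applies literally: an action is \emph{isometric} if
$\alpha^{(2)}(d)=d\ot1$.

\begin{cor}\label{metric}
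If $n\geq3$, every c.q.g.\ acting faithfully and isometrically on $(X,d)$ is classical.
Hence the quantum isometry group of this homogeneous Cantor set is its ordinary isometry
group.
\end{cor}

\begin{proof}
The numbers $d_i(x,y)$ are rational, so they are determined by $d(x,y)$. In particular
$d(x,y)$ determines whether $x$ and $y$ lie in the same $s$-panel. Suppose that they do,
and let $U$ be a clopen union of $s$-panels. Then $d$ does not take the value $d(x,y)$ on
$U\times(X\setminus U)$, nor on $(X\setminus U)\times U$. By Lemma \ref{sep},
$\pi_x(U)=\pi_y(U)$. Thus we have an action on the building, and Theorem \ref{main}
applies.
\end{proof}

\begin{rem}
The metric $d$ is bi-Lipschitz equivalent to the ultrametric $\max_id_i$. The balls of
the latter form a rooted tree, and the noncommutative quantum symmetry group of this tree
constructed in \cite{BGS} acts isometrically. So two equivalent homogeneous metrics on the
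same space can lie on opposite sides of the dichotomy.
\end{rem}

\section{Quantum symmetry groups of finite projective planes and generalized polygons}

Let $\Gamma,\Gamma'$ be finite simple graphs with adjacency matrices $A,A'$. A
\emph{quantum isomorphism} between them is a magic unitary $v$, indexed by their vertices,
such that $Av=vA'$. The graph $\Gamma$ has \emph{no quantum symmetry} if the entries of
every quantum isomorphism from $\Gamma$ to itself commute. Recall that the thick
generalized $3$-gons are exactly the incidence graphs of projective planes.

\begin{tw}\label{graph}
Let $\Gamma$ be a finite thick generalized $m$-gon, $m\geq3$, and let $\Gamma'$ be any
finite simple graph. Then the entries of every quantum isomorphism $v$ from $\Gamma$ to
$\Gamma'$ commute. Thus $\Gamma$ has no quantum symmetry, and every graph quantum
isomorphic to $\Gamma$ is isomorphic to $\Gamma$.
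\end{tw}

\begin{proof}
We have $A^kv=vA'^k$ for all $k$. So $v_{xx'}v_{yy'}\neq0$ implies
$(A^k)_{xy}=(A'^k)_{x'y'}$ for all $k$. Every pair $(x',y')$ occurs in such a non-zero
product, and so does every pair $(x,y)$. A thick generalized $m$-gon is the same thing as
a bipartite graph of diameter $m$, with all valencies at least three, in which vertices at
distance less than $m$ are joined by a unique geodesic. These conditions can be read off
from the numbers of walks, so $\Gamma'$ satisfies them too.

Colour the two halves of each graph with the same two colours. The sum of the $v_{xx'}$
over all $x'$ of the colour of $x$ does not depend on $x$, because $v$ preserves the
parity of distances. It is a projection commuting with all entries of $v$. Cutting down by
it or by its complement, and in the second case exchanging the colours of $\Gamma'$, we may
assume that $v$ preserves colours.

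Let $x,y$ be adjacent. As in \cite{Sch}, the absence of $4$-cycles makes their rows
commute. Indeed, for $x'\neq x''$ the product $v_{xx'}v_{yy'}v_{xx''}$ vanishes unless
$y'$ is a common neighbour of $x'$ and $x''$. There is at most one such $y'$, and the sum
over all $y'$ is zero, so the product always vanishes. Hence
$v_{xx'}v_{yy'}=v_{xx'}v_{yy'}v_{xx'}$ is selfadjoint.

It follows that $u_{xy,x'y'}=v_{xx'}v_{yy'}$, with $x,x'$ of the first colour, is a magic
unitary indexed by the edges. Summing it over the edges at $x'$, or over the edges at $x$,
gives $v_{xx'}$, and similarly for $y$. So $u$ is a quantum isomorphism of buildings whose
entries generate the same algebra as those of $v$, and Theorem \ref{main} applies. A
character of this algebra turns $v$ into a graph isomorphism.
\end{proof}

Man\v{c}inska and Roberson proved in \cite{MR} that two finite graphs are quantum
isomorphic if and only if they receive the same number of homomorphisms from every planar
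graph. This gives a statement in which no operator algebra appears.

\begin{cor}
A finite thick generalized $m$-gon, $m\geq3$, is determined up to isomorphism, among all
finite simple graphs, by the numbers of homomorphisms into it from planar graphs. In
particular, two finite projective planes whose incidence graphs have the same such numbers
are isomorphic or dual to each other.
\end{cor}

\begin{rem}
Thickness cannot be dropped. Subdividing each edge of the complete bipartite graph
$K_{4,4}$ gives a generalized $4$-gon which is not thick, and the quantum permutation group
of four points acts faithfully on it.
\end{rem}

\section{Remarks on Euclidean buildings}

In \cite{BGS} quantum symmetries of a Cantor set are obtained from those of a rooted tree.
In higher rank the tree is replaced by a Euclidean building, and our theorem can be read in
the opposite direction.

Let $\mathcal{B}$ be a thick, locally finite Euclidean building of irreducible type, and let
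$o$ be a special vertex (see \cite[Chapter 11]{AB}). Divide the chambers of $\mathcal{B}$
into finite spheres according to their gallery distance from the set of chambers containing
$o$. By a \emph{quantum symmetry of $(\mathcal{B},o)$} we mean a direct sum $u=(u_{cc'})$ of
magic unitaries, one for each sphere, which commutes with the adjacency matrix of each type.

\begin{cor}\label{affine}
If $\mathcal{B}$ has dimension at least two, then the entries of every quantum symmetry of
$(\mathcal{B},o)$ commute.
\end{cor}

\begin{proof}
The matrix of the relation $\delta=w$ is a product of adjacency matrices, so $u$ satisfies
\eqref{weyl}. For a chamber $d$ let $\bar d$ be the nearest chamber containing $o$, and put
$\mathcal{B}_w=\{d:\delta(\bar d,d)=w\}$. The elements $w$ which occur correspond to the
chambers of a fixed sector with tip $o$, and they form a directed set in the weak order. By
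\eqref{weyl}, $u$ restricts to a magic unitary on each $\mathcal{B}_w$, and
$u_{dd'}=u_{\bar d\bar d'}u_{dd'}$. Let $w_1$ precede $w$ in the weak order. For
$d,d'\in\mathcal{B}_w$ let $e,e'\in\mathcal{B}_{w_1}$ be the chambers lying on minimal
galleries from $\bar d$ to $d$ and from $\bar d'$ to $d'$. Then \eqref{weyl} and (B1) give
\[ u_{dd'}=u_{\bar d\bar d'}u_{ee'}u_{dd'}=u_{ee'}u_{dd'}. \]
So along a cofinal sequence of elements $w$ we obtain a quantum bijection of the space
$X=\varprojlim\mathcal{B}_w$.

This space is the set of sectors with tip $o$, that is, the set of chambers of the building
at infinity, and it maps onto each $\mathcal{B}_w$. Two sectors lie in the same $s$-panel
exactly when their codimension one faces of type $s$ coincide. Such a face is a union of
panels of $\mathcal{B}$. Hence $X$ is a profinite building, and $\LC(X_s)$ is generated by
the functions which record these panels. By \eqref{weyl}, for a panel $P'$ of $\mathcal{B}$
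the sum $\sum_{c'\in P'}u_{cc'}$ depends only on the panel of $c$ of the same type, and
similarly for columns. Our quantum bijection is therefore a quantum isomorphism. The
building $X$ is irreducible and its rank is the dimension of $\mathcal{B}$, so Theorem
\ref{main} applies.
\end{proof}

The base point matters in this proof, since it provides the finite partitions of the
boundary. Without it one is led to the locally compact quantum automorphism groups of
\cite{RV}, about which we make no claim here.

\end{document}
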